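# The exact order of the error term in the asymptotic formula for the ranks of homotopy groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a rationally hyperbolic, simply connected finite complex of dimension $n$, and let $\alpha$ be the exponential growth rate of the ranks of its homotopy groups. We prove that $\operatorname{rk}\pi_k(X)=O(e^{\alpha k}/k)$, and that this order is attained in a positive proportion of all degrees. We also prove that $\sum_{i=k+2}^{k+n}\operatorname{rk}\pi_i(X)\ge c\,e^{\alpha k}/k^{\kappa}$ for all large $k$, with an explicit $\kappa$. Hence, for every such $X$, the error term in the asymptotic formula of Félix, Halperin and Thomas is eventually negative and of exact order $(\log k)/k$.

## 1. Introduction

Throughout, $X$ is a simply connected space whose rational cohomology is finite dimensional and vanishes above degree $n$. We write $\operatorname{rk}\pi_i=\dim\pi_i(X)\otimes\mathbb Q$. We assume that $X$ is rationally hyperbolic, meaning that $\sum_i\operatorname{rk}\pi_i=\infty$. Then
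$$\alpha=\limsup_i\frac{\log\operatorname{rk}\pi_i}{i}$$
satisfies $0<\alpha<\infty$ ([FHT82], [FHT01, §33]). Define $R_k$ and $\varepsilon_k$ by
$$R_k=\sum_{i=k+2}^{k+n}\operatorname{rk}\pi_i=e^{(\alpha+\varepsilon_k)k}.$$

### Previous results

Félix, Halperin and Thomas [FHT06, Theorem 1] proved that $\varepsilon_k\to0$ if the generators of the homotopy Lie algebra have exponential growth rate less than $\alpha$. They removed this hypothesis in [FHT09].

The best general bounds I know of are theirs [FHT13]; see also [FH17, §10]. For some constants $\gamma,C$ and all large $k$,
$$e^{\alpha k-\gamma k/\log k}\le R_k\le Ce^{\alpha k}. \tag{1}$$
Equivalently, $-O(1/\log k)\le\varepsilon_k\le O(1/k)$. As [FH17, §10] points out, the lower error term $\gamma(\log k)/k$ printed in Theorems 12.10 and 12.11 of their book *Rational Homotopy Theory II* is a typo for $\gamma/\log k$.

Lambrechts [La] obtained the order $e^{\alpha k}/k$ under an additional analytic hypothesis on the loop space Poincaré series. His result covers, for example, complexes of category at most 2.

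### New results

Let $m$ be the rational Lusternik–Schnirelmann category of $X$, so that $1\le m\le n/2$. Put
$$S(z)=\sum_i\dim H_i(\Omega X;\mathbb Q)z^i,\qquad C_0=m\,2^{m+1}(m+1)!,\qquad \kappa=\frac{C_0e^\alpha}{\log2}.$$

**Theorem.** *For every $X$ as above, the following hold.*

**(a)** *There is a constant $C$ such that, for all $k\ge2$,*
$$\operatorname{rk}\pi_k\le C\,\frac{e^{\alpha k}}k.$$

**(b)** *There are $c,c'>0$ such that, for all large $k$,*
$$R_k\ \ge\ c\,\frac{e^{\alpha k}}{S(e^{-\alpha-1/k})}\ \ge\ c'\,\frac{e^{\alpha k}}{k^\kappa}.$$

**(c)** *For each $\lambda\in(0,1)$ there is $c>0$ such that, for all large $k$, at least $ck$ integers $i\in[\lambda k,k]$ satisfy $\operatorname{rk}\pi_i\ge c\,e^{\alpha i}/i$.*

**Corollary.** *For every $X$ as above,*
$$-\kappa\,\frac{\log k}k-O\Big(\frac1k\Big)\ \le\ \varepsilon_k\ \le\ -\frac{\log k}k+O\Big(\frac1k\Big),$$
*and $0<\limsup_k\,k e^{-\alpha k}\operatorname{rk}\pi_k<\infty$.*

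Thus both sides of (1) are improved. In the lower bound, the loss $e^{\gamma k/\log k}$ becomes a power of $k$. The upper bound gains a factor $k$, and by (c) its order is optimal for each individual $X$.

I do not prove that $R_k\ge ce^{\alpha k}/k$ for *every* large $k$ in general. Part (b) gives this whenever $S(z)=O(1/(e^{-\alpha}-z))$ as $z$ increases to $e^{-\alpha}$ through real values.

### Method

We regard $a_i=e^{-\alpha i}\operatorname{rk}\pi_i$ as a measure on the integers. Section 3 derives inequalities for this measure from the mapping theorem. They are quantitative relatives of the Félix–Halperin argument bounding rational Gottlieb groups [FH82].

Section 4 shows that the weighted cohomology of the connected covers of $X$ has uniform exponential tails. Section 5 deduces the lower bounds.

Section 6 shows that the measure cannot concentrate on a sparse generalized arithmetic progression. By the theorems of Balog–Szemerédi and Freiman, convolution therefore flattens its peaks. Section 7 deduces (a) and (c).

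## 2. Preliminaries

Unless stated otherwise, $C$ and $c$ denote positive constants that depend only on $X$ and may change from line to line. An interval means its set of integer points. For $E\subset\mathbb Z$, we write $rE$ for the $r$-fold sumset $E+\dots+E$.

Put $\rho=e^{-\alpha}<1$. Graded vector spaces are rational, nonnegatively graded and of finite type. For such a space $U$, write
$$U(z)=\sum_i\dim U^i\,z^i,\qquad \operatorname{wt}U=U(\rho),\qquad U^E=\bigoplus_{i\in E}U^i.$$
If $U=U^{\ge2}$, define $sU$ by $(sU)^i=U^{i+1}$. The symbol $\preceq$ denotes coefficientwise inequality.

If $U=U^{\ge1}$ and $0<z<1$, the free graded commutative algebra $\Lambda U$ satisfies
$$\log(\Lambda U)(z)\le\sum_i\dim U^i\frac{z^i}{1-z^i}\le\frac{U(z)}{1-z}. \tag{2}$$

### Connected covers

Let $(\Lambda V,d)$ be the minimal Sullivan model of $X$. Then $V=V^{\ge2}$, $\dim V^i=\operatorname{rk}\pi_i$, and $dV^i\subset\Lambda^{\ge2}V^{<i}$. Set
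$$a_i=\rho^i\dim V^i,\qquad a(E)=\sum_{i\in E}a_i.$$
By the definition of $\rho$, we have $\limsup a_i^{1/i}=1$.

For $j\ge2$, let $Y_j=(\Lambda V^{\ge j},d)$ be the quotient of $\Lambda V$ by the ideal generated by $V^{<j}$. Put
$$H_j(z)=H(Y_j)(z),\qquad h_j(i)=\rho^i\dim H^i(Y_j),\qquad S_j(z)=(\Lambda sV^{\ge j})(z).$$
Then $S_2=S$, $h_j(0)=1$, and $h_j(i)=0$ for $0<i<j$.

The mapping theorem ([FH82], [FHT01, §29]) says that if one minimal Sullivan algebra surjects onto another, the category of the second is at most that of the first. Since cup length is at most category, it gives:

**(M)** *In each $Y_j$, every product of $m+1$ cocycles of positive degree is a coboundary.*

### Modules

We use standard facts about semifree modules and the model of the path fibration [FHT01, §§6, 14, 16].

Let $A=(\Lambda U,d)$ be a minimal Sullivan algebra with $U=U^{\ge2}$. Call a differential graded module $A\otimes M$ *minimal* if $dM\subset A^+\otimes M$. In that case $dM^i\subset A\otimes M^{<i}$, so the module is semifree. For any differential graded module $F$, filtering by the degree in $M$ gives
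$$H\big(F\otimes_A(A\otimes M)\big)(z)\preceq H(F)(z)\,M(z). \tag{3}$$

Every $F$ has a minimal resolution $A\otimes T\xrightarrow{\simeq}F$, and $T\cong\operatorname{Tor}^A(\mathbb Q,F)$. For $F=\mathbb Q$ one has $T\cong\Lambda sU$. Hence (3) gives
$$\operatorname{Tor}^A(\mathbb Q,F)(z)\preceq H(F)(z)\,(\Lambda sU)(z). \tag{4}$$

Apply (4) to the subalgebra $A=\Lambda V^{[j,j')}$ of $Y_j$ and the semifree $A$-module $F=Y_j$. This gives
$$H_{j'}(z)\preceq H_j(z)\,(\Lambda sV^{[j,j')})(z)\qquad(j\le j'). \tag{5}$$

Finally, let $Y_j\otimes T$ be the minimal resolution of $\mathbb Q$ over $Y_j$. For $i>0$, the connecting map $T^i\to H^{i+1}(Y_j^+\otimes T)$ is injective. So (3), with $F=Y_j^+$, gives
$$S_j(z)-1\preceq z^{-1}\big(H_j(z)-1\big)S_j(z). \tag{6}$$

## 3. Inequalities from finite category

Let $\bar V$ be a copy of $V$ with the same degrees. Let $\mathcal M_j=Y_j\otimes\bar V^{\ge j}$ be the module of Kähler differentials of $Y_j$. Its universal derivation $\partial:Y_j\to\mathcal M_j$ has degree 0 and sends $v$ to $\bar v$. Its differential is determined by $d\partial=\partial d$. It is a minimal module because $dV$ is decomposable.

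For $2\le t\le j$, let
$$\mathcal M_{t,j}=\mathcal M_t\big/\big(Y_t\otimes\bar V^{[t,j)}\big)=Y_t\otimes\bar V^{\ge j}.$$
This is a minimal $Y_t$-module, and $Y_j\otimes_{Y_t}\mathcal M_{t,j}=\mathcal M_j$.

Throughout this section we assume that
$$2\le t\le j,\qquad E\subset[j,2j-2],\qquad a(E)\ge2m\rho^j. \tag{7}$$
Put $W=V^E$. Decomposable elements of $Y_j$ have degree at least $2j$. Hence $dW=0$ in $Y_j$, and $d\bar W=0$ in $\mathcal M_j$.

The first lemma says that a projection of $\mathcal M_j$ onto $Y_j\otimes\bar W$ must be far from a chain map.

**Lemma 1.** *Let $p:\mathcal M_j\to Y_j\otimes\bar W$ be a $Y_j$-linear map of degree 0 that is the identity on $\bar W$. Suppose the image of $pd-dp$ lies in $Y_j\cdot G$, where $G\subset Y_j^+\otimes\bar W$ is a graded subspace. Then, for some $r\in[2,m+1]$,*
$$a(E)^r\le C_0\operatorname{wt}G^{rE}.$$

*Proof.* Consider the differential algebra $Y_j\otimes\Lambda\bar W$, with $d\bar W=0$. Let $\nabla$ be its derivation of degree 0 that equals $p\partial$ on $Y_j$ and vanishes on $\bar W$. It raises word length in $\bar W$ by one. Let $\mu:Y_j\otimes\Lambda\bar W\to\Lambda\bar W$ be the algebra map that kills $Y_j^+$. Then $\mu d=0$.

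Let $I$ be the ideal generated by all $\nabla^lG$ with $l\ge0$. It is stable under $\nabla$. The derivation $\nabla d-d\nabla$ vanishes on $\bar W$ and equals $(pd-dp)\partial$ on $Y_j$, so it takes values in $I$. Therefore so does
$$\nabla^{m+1}d-d\nabla^{m+1}=\sum_{l=0}^m\nabla^l(\nabla d-d\nabla)\nabla^{m-l}.$$

Let $w_0,\dots,w_m\in W$. By (M), $w_0\cdots w_m=dy$ for some $y\in Y_j$. Since $\nabla w_i=\bar w_i$ and $\nabla\bar w_i=0$,
$$(m+1)!\,\bar w_0\cdots\bar w_m=\mu\nabla^{m+1}dy=\mu(\nabla^{m+1}d-d\nabla^{m+1})y\in\mu(I).$$
Thus $\Lambda^{m+1}\bar W\subset\mu(I)$.

The ideal $\mu(I)$ is generated by the spaces $\mu\nabla^{r-1}G\subset\Lambda^r\bar W$ for $r\ge1$. The first of these is zero, because $G\subset Y_j^+\otimes\bar W$. The $r$-th is a quotient of $G^{rE}$, because $\Lambda^r\bar W$ is concentrated in the degrees $rE$. Hence
$$\operatorname{wt}\Lambda^{m+1}\bar W\le\sum_{r=2}^{m+1}a(E)^{m+1-r}\operatorname{wt}G^{rE}.$$

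Each element of a homogeneous basis of $\bar W$ has weight at most $\rho^j$. Counting products of distinct basis elements and using (7), we get
$$\operatorname{wt}\Lambda^{m+1}\bar W\ge\frac{(a(E)-m\rho^j)^{m+1}}{(m+1)!}\ge\frac{a(E)^{m+1}}{2^{m+1}(m+1)!}.$$
One of the $m$ summands above is therefore at least $a(E)^{m+1}/C_0$. ∎

We apply Lemma 1 to two different projections.

**Proposition 2.** *Under (7), there is $r\in[2,m+1]$ such that both*
$$a(E)^r\le C_0\,a(rE-1) \tag{8}$$
*and*
$$a(E)^r\le C_0\sum_{l\ge t}h_t(l)\,a\big((rE-l)\cap[j,\infty)\big). \tag{9}$$

*Proof.* Put $M=\bar V^{\ge j}$ and consider the exact sequence
$$0\to Y_t^+\otimes M\to\mathcal M_{t,j}\to M\to0.$$
Let $Z\subset M$ be the kernel of its connecting homomorphism, and let $Z'$ be a graded complement of $Z$. Then $(Z')^{i-1}$ embeds both in $M^{i-1}$ and in $H^i(Y_t^+\otimes M)$. By (3),
$$\dim(Z')^{i-1}\le\min\Big\{\dim V^{i-1},\ \sum_{l\ge t}\dim H^l(Y_t)\dim M^{i-l}\Big\}. \tag{10}$$

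Lift $Z$ linearly to cocycles of $\mathcal M_{t,j}$, and map these to $\mathcal M_j$. This gives cocycles $\tilde z\in z+Y_j^+\otimes M$ for $z\in Z$.

Let $\phi$ be the $Y_j$-linear endomorphism of $\mathcal M_j$ that sends each $z\in Z$ to $\tilde z$ and fixes $Z'$. It is unitriangular for the filtration by degree in $M$, hence bijective. It is the identity in degrees less than $2j$.

Let $\mathrm{pr}:M\to\bar W$ be the projection, and set $p=(1\otimes\mathrm{pr})\phi^{-1}$. Then $p$ is the identity on $\bar W$. The map $dp$ vanishes on $\phi(M)$, and $pd$ vanishes on $\phi(Z)$. Since $pd-dp$ is $Y_j$-linear, its image is generated by
$$G=pd(Z')\subset Y_j^+\otimes\bar W.$$
We have $\dim G^i\le\dim(Z')^{i-1}$. Multiply (10) by $\rho^i$, sum over $i\in rE$, and apply Lemma 1. ∎

**Proposition 3.** *Under (7), suppose that $E=[j,k]$. Then, for some $r\in[2,m+1]$ and every $x>0$,*
$$a(E)^r\le C_0\,e^{mk/x}\,S_t(\rho e^{-1/x})\sum_l h_t(l)\,a\big(E\cap[k+2-l,k]\big). \tag{11}$$

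*Proof.* As a graded module, $\mathcal M_{t,j}=\mathcal M'\oplus\mathcal M''$, where
$$\mathcal M'=Y_t\otimes\bar W,\qquad \mathcal M''=Y_t\otimes\bar V^{>k}.$$
The summand $\mathcal M'$ is a differential submodule. Give $\mathcal M''$ the quotient differential $d''$, which makes it a minimal module. On $\mathcal M''$ we have $d=d''+\psi$, where $\psi:\mathcal M''\to\mathcal M'$ is $Y_t$-linear of degree 1 and $d\psi+\psi d''=0$. The image of $\psi$ lies in degrees at least $k+2$.

Let $F\subset\mathcal M'$ be the sum of $(\mathcal M')^{\ge k+2}$ and a complement to the cocycles in $(\mathcal M')^{k+1}$. Then $F$ is a differential submodule containing the image of $\psi$, and $H(F)=H^{\ge k+2}(\mathcal M')$. By (3),
$$\operatorname{wt}H(F)\le\sum_lh_t(l)\,a\big(E\cap[k+2-l,k]\big). \tag{12}$$

Take a minimal resolution $\varphi:Y_t\otimes T\to F$. By (4), $T(z)\preceq H(F)(z)S_t(z)$. In particular, $T=T^{\ge k+2}$.

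Since $\mathcal M''$ is semifree, $\operatorname{Hom}_{Y_t}(\mathcal M'',\varphi)$ is a quasi-isomorphism. Hence
$$\psi=\varphi\psi'+d\eta-\eta d''$$
for some $Y_t$-linear maps $\psi':\mathcal M''\to Y_t\otimes T$ and $\eta:\mathcal M''\to F$, of degrees 1 and 0 respectively.

Define $p_t:\mathcal M_{t,j}\to\mathcal M'$ to be the identity on $\mathcal M'$ and $\eta$ on $\mathcal M''$. Then $p_td-dp_t$ vanishes on $\mathcal M'$. On $\mathcal M''$ it equals $\psi+\eta d''-d\eta=\varphi\psi'$. Its image therefore lies in $Y_t\cdot\varphi(T)$.

Extend scalars from $Y_t$ to $Y_j$. We obtain a map $p$ as in Lemma 1, with $G$ the image of $\varphi(T)$. Indeed, $G\subset Y_j^+\otimes\bar W$ because $G$ lies in degrees greater than $k$. Since $rE\subset[0,(m+1)k]$,
$$\operatorname{wt}G^{rE}\le\operatorname{wt}H(F)\cdot\operatorname{wt}(\Lambda sV^{\ge t})^{\le mk}\le\operatorname{wt}H(F)\cdot e^{mk/x}S_t(\rho e^{-1/x}).$$
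Now apply Lemma 1 and (12). ∎

## 4. Uniform estimates for the connected covers

The next lemma is a weighted form of the growth argument of [FHT82].

**Lemma 4.** *For every $j\ge2$, we have $a([j,2j-2])\le C_0$. Consequently, for $2\le t\le x$,*
$$a([t,x])\le C_0\big(\log_2(x/t)+2\big), \tag{13}$$
$$S_t(\rho e^{-1/x})\le C(x/t)^\kappa,\qquad Y_t(\rho e^{-1/x})\le C(x/t)^\kappa. \tag{14}$$

*Proof.* Put $\sigma(j)=a([j,2j-2])/C_0$, and suppose that $\sigma(j)>1$. Then (7) holds for $t=j$ and $E=[j,2j-2]$. Take $r$ as in (8), and put $j'=rj-1>j$. Since $rE-1\subset[j',2j'-2]$,
$$\sigma(j')\ge a(E)^r/C_0^2\ge\sigma(j)^r.$$
Iterating gives an increasing sequence of integers along which $j^{-1}\log\sigma(j)$ is positive and nondecreasing. This contradicts $\limsup a_i^{1/i}=1$, and proves the first assertion.

In particular, each block $(2^l,2^{l+1}]$ with $l\ge0$ has mass at most $C_0$. This gives (13). It also gives $\sum_{i>x}a_ie^{-(i-1)/x}\le C$.

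Now put $z=\rho e^{-1/x}$. By (2), both $\log S_t(z)$ and $\log Y_t(z)$ are at most
$$\sum_{i\ge t}\dim V^i\Big(z^{i-1}+\frac{\rho^{2i-2}}{1-\rho}\Big)\le\rho^{-1}a([t,x])+C.$$
Here we used the convergence of $\sum_i\dim V^i\rho^{2i}$. Now (13) gives (14). ∎

Fix an integer $j_0\ge2$ with $\rho e^{1/j_0}<1$, and put $\mathcal D=\{j_0,2j_0,4j_0,\dots\}$.

**Lemma 5.** *There is a constant $C$ such that the following hold for all $j\in\mathcal D$.*

(i) $\sum_ih_j(i)e^{i/j}\le C$.

(ii) *If $B\ge1$ and $ia_i\le B$ for all $i\le N$, then*
$$h_j(i)\le C\,\frac Bj\,e^{-i/j}\qquad(1\le i\le N).$$

*Proof.* Let $u_j(i)$ be the weight of the degree $i$ part of $\Lambda sV^{[j,2j)}$. Write $*$ for convolution of sequences. By (5), (2) and (13),
$$h_{2j}\le h_j*u_j,\qquad \sum_iu_j(i)e^{i/(2j)}\le C. \tag{15}$$

(i) Put $x_j=H_j(\rho e^{1/j})$. We have $x_{j_0}<\infty$ by (5), because $H_2$ is a polynomial, $V^{<j_0}$ is finite dimensional, and $\rho e^{1/j_0}<1$.

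By (14), $H_j(\rho e^{-1/j})\le Y_j(\rho e^{-1/j})\le C$. So (15) and Hölder's inequality give
$$x_{2j}\le C\,H_j(\rho e^{1/(2j)})\le C\,x_j^{3/4}H_j(\rho e^{-1/j})^{1/4}\le C\,x_j^{3/4}.$$
Hence $x_j$ is bounded on $\mathcal D$.

(ii) Put
$$y_j=\frac jB\max_{1\le i\le N}h_j(i)e^{i/j}.$$
Then $y_{j_0}\le j_0x_{j_0}$, and $y_j=0$ for $j>N$.

Suppose that $2j\le N$ and $1\le i\le N$. Every monomial of positive degree is a generator times a monomial, and $a_l\le B/j$ for $j\le l\le N$. Therefore
$$h_j(i)e^{-i/j}\le\sum_{l=j}^i a_l\,e^{-(i-l)/j}\operatorname{wt}Y_j^{i-l}\le\frac Bj\,Y_j(\rho e^{-1/j})\le C\frac Bj.$$
Combining this with the definition of $y_j$, with exponents $1/4$ and $3/4$, gives
$$h_j(i)e^{i/(2j)}\le C\frac Bj\,y_j^{3/4}.$$

In the same way, $u_j(i)\le\rho^{-1}\sum_{j\le l<2j}a_l\,u_j(i-l+1)$. So (15) gives $u_j(i)e^{i/(2j)}\le CB/j$.

Insert these two estimates in
$$h_{2j}(i)\le u_j(i)+\sum_{l=1}^ih_j(l)u_j(i-l),$$
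and use (15) again. We obtain $y_{2j}\le C(1+y_j^{3/4})$. Thus $y_j$ is bounded independently of $j$, $N$ and $B$. ∎

## 5. The lower bound

**Proposition 6.** *For every $\lambda\in(0,1)$, we have $\liminf_{k\to\infty}a([\lambda k,k])>0$.*

*Proof.* **Step 1: long intervals.** We claim that $H_j(\rho)\ge1+\rho$ for all $j\in\mathcal D$.

Suppose not. By Lemma 5(i), the series $g(z)=z^{-1}(H_j(z)-1)$ converges beyond $\rho$. Hence $g(z)<1$ for some $z>\rho$. Since $g$ has no constant term, (6) implies $S_j\preceq1/(1-g)$. So $S_j(z)<\infty$. This is impossible, because $\sum_i\dim V^iz^i$ has radius of convergence $\rho$.

By Lemma 5(i), there is $K\ge1$ such that $\sum_{i>Kj}h_j(i)\le\rho/2$ for all $j\in\mathcal D$. By the claim and (2),
$$1+\frac\rho2\le\operatorname{wt}Y_j^{\le Kj}\le\exp\frac{a([j,Kj])}{1-\rho}.$$
Choosing $j\in\mathcal D$ with $k/2<Kj\le k$, we conclude that
$$a([k/(2K),k])\ge c\qquad\text{for all large }k. \tag{16}$$

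**Step 2: moving mass to the right.** Put $E_k=[\lceil k/2\rceil+1,k]$. We prove the following statement.

$(*)$ *For all $\delta,\lambda\in(0,1)$ there is $\delta'\in(0,1)$ such that, for large $k$, the inequality $a(E_k)\ge\delta$ implies $a([\lambda k,k])\ge\delta'$.*

Fix $R\ge2$. For large $k$, choose $t\in\mathcal D$ with $R\le k/t<2R$. If $a(E_k)\ge\delta$ and $k$ is large, then (7) holds with $j=\lceil k/2\rceil+1$ and $E=E_k$.

Apply (11) with $x=k$, and split the sum at $l=(1-\lambda)k$. Lemmas 4 and 5(i) give
$$\delta^{m+1}\le CR^\kappa\Big(a([\lambda k,k])+e^{-(1-\lambda)R}\Big),$$
with $C$ independent of $R$. Choosing $R$ so that $CR^\kappa e^{-(1-\lambda)R}\le\delta^{m+1}/2$ proves $(*)$.

**Step 3: iteration.** Put $k_0=k$, $k_{\nu+1}=\lceil3k_\nu/4\rceil$ and $J_\nu=[3k_\nu/4,k_\nu]$. There is a fixed $L$ such that $J_0,\dots,J_L$ cover $[k/(2K),k]$ for all large $k$. By (16), one of these intervals has mass at least $c/(L+1)$.

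For large $k$ and $\nu\le L$,
$$J_\nu\cup J_{\nu+1}\subset[9k_\nu/16,k_\nu]\subset E_{k_\nu}.$$
Hence $(*)$ with $\lambda=3/4$ turns a lower bound for $a(J_{\nu+1})$ into one for $a(J_\nu)$. After at most $L$ applications, we get a positive lower bound for $a(J_0)$, and so for $a(E_k)$, that is independent of $k$. One more application of $(*)$, with the given $\lambda$, finishes the proof. ∎

**Proof of Theorem (b).** By Proposition 6, $a(E_{k+n})\ge c$ for all large $k$. Apply (11) to $E=E_{k+n}$, with $t=2$ and $x=k$. Since $h_2(l)=0$ for $l>n$, we get
$$c\le S(\rho e^{-1/k})\,a([k+2,k+n])\le S(\rho e^{-1/k})\,\rho^kR_k.$$
This is the first inequality of (b). The second follows from (14). ∎

## 6. Non-concentration and flattening

A *progression of rank $b$* is a set of integers with a presentation
$$P=\{x_0+n_1g_1+\dots+n_bg_b:\ 0\le n_i<L_i\},$$
where all parameters are integers and $L_i\ge1$. Its *volume* is $L_1\cdots L_b$.

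We use the following combination of the Balog–Szemerédi theorem and Freiman's theorem ([BS], [TV, Chapters 2 and 5]).

**(BSF)** *For every $\tau>0$ there is an integer $b\ge1$ with the following property. Let $A\subset\mathbb Z$ be finite and nonempty, and suppose that $x_1+x_2=x_3+x_4$ has at least $\tau|A|^3$ solutions in $A$. Then some progression $P$ of rank $b$ and volume at most $b|A|$ satisfies $|A\cap P|\ge|A|/b$.*

We first show that the differences of a sparse progression avoid a long range of scales.

**Lemma 7.** *For integers $b,D\ge1$ there is $\eta>0$ with the following property. If $P$ has rank $b$ and volume at most $\eta j$, then there is a real $t\ge1$ with $Dt\le j$ such that the sumset $(m+1)(P-P)$ is disjoint from $[t,Dt]$.*

*Proof.* Write $\|\cdot\|$ for distance to the nearest integer. Put $\epsilon=1/(3D^2)$ and $Q=3D^2(m+1)b$. Take $\eta<Q^{-b}/(2D)$. Since the volume is at least 1, we have $j\ge D$.

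Partition $(\mathbb R/\mathbb Z)^b$ into boxes with side lengths $1/(QL_i)$. Under the map $\theta\mapsto(g_i\theta)_i$, some box has a preimage in $\mathbb R/\mathbb Z$ of measure at least $Q^{-b}/(\eta j)>2D/j$. Subtracting one point of this preimage, we see that the set
$$\Theta=\{\theta:\ \|g_i\theta\|\le1/(QL_i)\text{ for all }i\}$$
has measure greater than $2D/j$.

For each integer $q\ge1$, the set of $\theta$ with $\|q\theta\|<1/j$ has measure at most $2/j$. So some $\theta\in\Theta$ satisfies $\|q\theta\|\ge1/j$ for all $q\in[1,D]$.

Every $x\in(m+1)(P-P)$ satisfies $\|x\theta\|\le\epsilon$. It therefore suffices to find $t$ such that $\|x\theta\|>\epsilon$ for all $x\in[t,Dt]$.

If $\|q\theta\|>\epsilon$ for all $q\in[1,D]$, take $t=1$.

Otherwise, choose $q\in[1,D]$ with $\xi=\|q\theta\|\in[1/j,\epsilon]$, and take $t=1/(2D\xi)$. Then $t\ge1$ and $Dt\le j$. For $x\in[t,Dt]$ we have $x\xi\in[1/(2D),1/2]$, so $\|xq\theta\|=x\xi$. Hence
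$$\|x\theta\|\ge\frac{\|xq\theta\|}q\ge\frac1{2D^2}>\epsilon.\qquad∎$$

**Proposition 8.** *For integers $b,K\ge1$ and $\delta\in(0,1)$, there is $\eta>0$ such that*
$$a(P\cap[j,Kj])\le\delta$$
*for every $j\ge2$ and every progression $P$ of rank $b$ and volume at most $\eta j$.*

*Proof.* The interval $[j,Kj]$ is covered by $K$ intervals of the form $[j',2j'-2]$ with $j'\ge j$. After replacing $\delta$ by $\delta/K$, it suffices to bound the mass of $E=P\cap[j,2j-2]$.

Let $R$ be a large power of 2 and $L$ a large integer, both to be chosen in terms of $\delta$. Put $D=j_0(2R)^L$, and take $\eta$ as in Lemma 7. Since $j\ge1/\eta$, we may decrease $\eta$ to ensure that $2m\rho^j\le\delta$.

Let $t$ be given by Lemma 7. Choose $t_1\in\mathcal D\cap[t,j_0t]$, and put
$$t_\nu=(2R)^{\nu-1}t_1\in\mathcal D,\qquad I_\nu=[t_\nu,Rt_\nu]\qquad(1\le\nu\le L).$$
Then $t_\nu\le j$. For $\nu<\nu'$, we also have $I_{\nu'}-I_\nu\subset[t,Dt]$.

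Fix $r\in[2,m+1]$. The set $rE-rE$ lies in $(m+1)(P-P)$, so it is disjoint from $[t,Dt]$. Hence the $L$ sets
$$F_{r,\nu}=(rE-I_\nu)\cap[j,\infty)\qquad(1\le\nu\le L)$$
are pairwise disjoint. They lie in $[j,2(m+1)j]$, which has mass at most $C$ by (13). Summing over $r$ and $\nu$, we find one $\nu$ such that $a(F_{r,\nu})\le C/L$ for all $r\in[2,m+1]$.

Suppose that $a(E)>\delta$. Then (9) applies with $t_\nu$ in place of $t$. By Lemma 5(i), the terms with $l\in I_\nu$ contribute at most $C/L$. The terms with $l>Rt_\nu$ contribute at most $Ce^{-R}$. Thus
$$\delta^{m+1}\le C\big(L^{-1}+e^{-R}\big),$$
where $C$ depends only on $X$. This is false if $L$ and $R$ were chosen large enough. ∎

**Proposition 9.** *For each integer $K\ge1$ and each $\delta>0$ there is $B_0$ with the following property. Let $B\ge B_0$ and $j\ge2$. Let $f$ be a sequence supported on $[j,Kj]$ with $0\le f(i)\le\min(a_i,B/j)$. Then*
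$$\|f*f*f\|_\infty\le\delta B/j.$$

*Proof.* Put $\beta=B/j$ and $M=3C_0K$. By (13), $\|f\|_1\le M$.

Suppose that $(f*f*f)(x)>\delta\beta$ for some $x$. Put $\gamma=\delta/(6M^2)$ and $A=\{i:f(i)\ge\gamma\beta\}$. Then
$$|A|\le\frac M{\gamma\beta}.$$

Triples with an entry outside $A$ contribute at most $3\gamma\beta M^2=\delta\beta/2$ to $(f*f*f)(x)$. So the number $\omega$ of triples in $A^3$ with sum $x$ satisfies
$$|A|^2\ge\omega\ge\frac\delta{2\beta^2}\ge\frac{\delta\gamma^2}{2M^2}|A|^2. \tag{17}$$

We have $\omega=\sum_{y\in A}(1_A*1_A)(x-y)$. By Cauchy–Schwarz, the number of solutions of $x_1+x_2=x_3+x_4$ in $A$ is
$$\|1_A*1_A\|_2^2\ge\frac{\omega^2}{|A|}\ge\Big(\frac{\delta\gamma^2}{2M^2}\Big)^2|A|^3.$$

Now (BSF) provides an integer $b$, independent of $B$, $j$ and $f$, and a progression $P$ of rank $b$. Its volume is at most $b|A|\le bMj/(\gamma B)$. By (17), $\beta|A|\ge\sqrt{\delta/2}$, so
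$$a(P\cap[j,Kj])\ge\gamma\beta\,\frac{|A|}b\ge\frac\gamma b\sqrt{\delta/2}.$$
The right side is independent of $B$, while the volume of $P$ divided by $j$ is $O(1/B)$. For large $B$ this contradicts Proposition 8. ∎

## 7. The upper bound

**Proof of Theorem (a).** Suppose that $ia_i$ is unbounded. Then there is a sequence of integers $N\to\infty$ along which
$$B:=Na_N=\max_{i\le N}ia_i\longrightarrow\infty.$$
Fix an integer $K\ge4$, to be chosen at the end. Below, the constants $C$ are independent of $K$, and $o(\cdot)$ refers to $N\to\infty$ along this sequence with $K$ fixed.

For large $N$, choose $j\in\mathcal D$ with $Kj/2<N\le Kj$. Let $f$ equal $a$ on $[j,N]$ and vanish elsewhere, and put $\beta=B/j$. Then
$$\|f\|_\infty\le\beta,\qquad\|f\|_1\le3C_0K,\qquad a_N\ge\beta/K.$$
By Proposition 9, $\|f^{*3}\|_\infty=o(\beta)$. Therefore
$$\|f^{*r}\|_\infty\le\|f\|_1^{r-3}\|f^{*3}\|_\infty=o(\beta)\qquad(3\le r\le K). \tag{18}$$

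For $j\le i\le N$, the differential of $Y_j$ maps $V^i$ into the degree $i+1$ part of $\Lambda^{\ge2}V^{[j,N]}$. Only word lengths at most $K$ occur, since $i+1\le Kj+1$. The kernel of this map embeds in $H^i(Y_j)$, because coboundaries are decomposable. Consequently
$$a_i\le h_j(i)+\rho^{-1}\sum_{r=2}^Kf^{*r}(i+1).$$

If $N/2\le i\le N$, then $i\ge Kj/4\ge j$. So Lemma 5(ii) and (18) give, uniformly for these $i$,
$$a_i\le Ce^{-K/4}\beta+\rho^{-1}(f*f)(i+1)+o(\beta). \tag{19}$$

In each term of $(f*f)(N+1)$, one of the two indices is at least $N/2$. Applying (19) to that index, we obtain
$$\begin{aligned}(f*f)(N+1)&\le2\sum_{N/2\le i\le N}a_i\,f(N+1-i)\\&\le CKe^{-K/4}\beta+2\rho^{-1}f^{*3}(N+2)+o(\beta)\\&\le CKe^{-K/4}\beta+o(\beta).\end{aligned}$$

Substituting this into (19) with $i=N$ gives
$$\frac\beta K\le a_N\le\big(CKe^{-K/4}+o(1)\big)\beta.$$
This is a contradiction if $K$ is chosen so that $CK^2e^{-K/4}<1$. Hence $ia_i$ is bounded, which is (a). ∎

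**Proof of Theorem (c).** Fix $\lambda\in(0,1)$. By Proposition 6 and part (a), there are $c_1,C_1>0$, depending on $\lambda$, such that for all large $k$,
$$a([\lambda k,k])\ge c_1\qquad\text{and}\qquad a_i\le C_1/k\quad\text{for } i\in[\lambda k,k].$$
The indices with $a_i<c_1/(2k)$ contribute at most $c_1/2$ to this mass. So at least $c_1k/(2C_1)$ indices $i\in[\lambda k,k]$ satisfy
$$a_i\ge\frac{c_1}{2k}\ge\frac{\lambda c_1}{2i}.\qquad∎$$

The bounds on $\varepsilon_k$ in the Corollary follow by taking logarithms in (a) and (b). Its last assertion follows from (a) and (c).

**Remark.** Parts (a) and (c) also hold for any simply connected space of finite rational type and finite rational category with $0<\alpha<\infty$, provided its rational Betti numbers have exponential growth rate less than $\alpha$. Given finite category and $0<\alpha<\infty$, their proofs use finite dimensionality of the cohomology only to obtain $x_{j_0}<\infty$ in Lemma 5. Under the weaker hypothesis, this follows from (5) once $j_0$ is large enough.
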